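\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Gw}{\mathcal{G}^{\rm w}}
\newcommand{\Gf}{\mathcal{G}^{\rm f}}
\newcommand{\V}{\mathrm{V}}

\begin{document}

\title[Sharp Thresholds on the Nishimori Line]
{Sharp Thresholds for Gaussian Spin Glasses on the Nishimori Line in All Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Ising systems on $\Z^d$ whose couplings are independent Gaussian
variables with mean and variance both equal to $\lambda$. Three results are
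obtained in every dimension $d\geq 2$. (a) The Edwards-Anderson model has a point
$\lambda_*$ below which the correlations decay faster than any power, and above
which the free energy of a droplet diverges along a set of scales of upper
density one. This excludes an intermediate phase with power-law correlations and
scale-invariant domain walls. (b) On a large torus, the domain wall free energy
passes from zero to infinity within a window of vanishing width. (c) The same
holds for the $\Z_2$ gauge models, that is, for optimal decoding of the toric
codes under Gaussian noise. The proof uses the fact that the disorder,
conditioned on one Gibbs sample, is log-concave and has a reflection symmetry.
We do not prove that $\lambda_*$ is also the threshold for spontaneous
magnetization.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Nishimori line \cite{Ni} is the curve in the phase diagram of a spin glass on
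which the Gibbs measure is a Bayesian posterior distribution. On this line the
Edwards-Anderson model describes the recovery of signs from noisy observations of
their products \cite{AMM}. The model and its gauge analogues also describe the
optimal decoding of topological quantum codes \cite{DKLP,WHP}. The spin model is
known to have a disordered phase \cite{AB,PW} and an ordered one \cite{AMM,HM}.
The transition between them is commonly located by means of the free energy of a
domain wall, see e.g.\ \cite{HPP}. On large scales this random variable is
expected to vanish on one side of the transition, to diverge on the other side,
and to be of order one at a single point only.

The last assertion is a statement of sharpness. For ferromagnets such statements
follow from differential inequalities \cite{ABF,DRT}, and by now they cover wide
classes of real-valued spins \cite{EHL,PV}. These proofs need random currents or
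monotone percolation representations, which frustration destroys. There is also
an obstruction of principle. For other groups of spins, inference problems of the
same form do have scale-invariant phases, see \cite{GSe} and the example in
subsection \ref{ss-com}. A proof for Ising spins has to show that no such phase
emerges on large scales. In two dimensions, Read and Ludwig \cite{RL} argued
against one scenario of this kind, the metallic phase, by means of free fermions.
We know of no earlier rigorous result of this type in three or more dimensions.

In this article we prove the sharpness of the domain wall transition for Gaussian
couplings in all dimensions. Our method applies to every translation invariant
finite range system with a $\Z_2$ gauge symmetry. It rests on the following
observation. Given one sample $\sigma$ of the Gibbs measure, the couplings $J$
have a uniformly log-concave law. As $\sigma^2=1$, this law is invariant under
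the reflection $J\mapsto J\sigma$. Hence a function of $J$ whose gradient is
nearly gauge covariant must be nearly gauge invariant. A multiscale argument then
shows that a function which is invariant under local gauge transformations, and
which detects a domain wall, has a large gradient. For the order parameter the
mean square of the gradient is the derivative along the Nishimori line.

In Section \ref{s2} we define the models and the gauge projections, and show that
for almost all $\lambda$ the wired and free boundary conditions give the same
bond expectations. Section \ref{s3} contains the results. Theorems \ref{t1} and
\ref{t2} concern general gauge structures: the first is an improved Poincar\'e
inequality, the second is a differential inequality on the torus. Theorem
\ref{t3} is the sharp threshold for spin and gauge models on the torus. Theorems
\ref{t4} and \ref{t5} deal with the Edwards-Anderson model in $\Z^d$, and the
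latter gives the dichotomy (a) of the abstract. The section ends with comments on
earlier work and on what is left open. The two main tools are developed in
Section \ref{s4}. Theorems \ref{t1}, \ref{t2} are proven in Section \ref{s5}, and
Theorems \ref{t3} -- \ref{t5} in Section \ref{s6}.

\section{Gauge Formalism on the Nishimori Line}\label{s2}

Let $E$ be a finite set, whose elements are called bonds. The couplings
$J=(J_e)_{e\in E}$ are independent Gaussian variables with mean $\lambda>0$ and
variance $\lambda$. We write $\E$ for the expectation, $\|\cdot\|$ for the
corresponding $L^2$-norm, and $\partial_e=\partial/\partial J_e$. A function of
$J$ is called \emph{smooth} if it and all its derivatives are bounded. For
$A\subset E$, the operator $\E_A$ integrates out $J_A=(J_e)_{e\in A}$, and
$\V_A(f)=\|f-\E_Af\|^2$. The Gaussian Poincar\'e inequality reads
\begin{equation}\label{poi}
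\V_A(f)\leq\lambda\sum_{e\in A}\|\partial_ef\|^2 .
\end{equation}

\subsection{Finite systems and gauge projections}

For a subgroup $\cK$ of $\{\pm1\}^E$, we set
\[
Z_\cK(J)=\sum_{\sigma\in\cK}e^{(J,\sigma)},\qquad
\langle h\rangle_\cK=\frac1{Z_\cK(J)}\sum_{\sigma\in\cK}h(\sigma)e^{(J,\sigma)} .
\]
Products such as $J\sigma$ are taken coordinatewise. The joint density of $J$ and
of a sample $\sigma$ of $\langle\cdot\rangle_\cK$ is
\begin{equation}\label{joint}
\gamma(J)\,\frac{e^{(J,1+\sigma)}}{Z_\cK(J)},\qquad
\gamma(J)=\prod_{e\in E}\frac{e^{-J_e^2/2\lambda-\lambda/2}}{\sqrt{2\pi\lambda}} .
\end{equation}
It is invariant under the involution
\begin{equation}\label{swap}
(J,\sigma)\mapsto(J\sigma,\sigma).
\end{equation}
Let $\chi:\cK\to\{\pm1\}$ be a character. A function $f$ is called
$\chi$-\emph{covariant} if $f(J\tau)=\chi(\tau)f(J)$ for all $\tau\in\cK$. We define
\[
\Pi^\chi_\cK f(J)=\langle\chi(\sigma)f(J\sigma)\rangle_\cK .
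\]
This operator fixes the $\chi$-covariant functions, and its values are
$\chi$-covariant. By (\ref{swap}) it is a self-adjoint contraction. Hence it is
the orthogonal projection onto the $\chi$-covariant functions, and
\begin{equation}\label{dist}
2\|f-\Pi^\chi_\cK f\|^2=\E\big\langle[f(J)-\chi(\sigma)f(J\sigma)]^2\big\rangle_\cK .
\end{equation}
We write $\Pi_\cK$ if $\chi=1$, and $\Pi^e_\cK$ if $\chi(\sigma)=\sigma_e$. If $f$
is smooth and $\cK$-invariant, then $\Pi^e_\cK\partial_ef=\partial_ef$. For
$A\subset E$, a subgroup of $\{\pm1\}^A$ is regarded as a subgroup of
$\{\pm1\}^E$ acting trivially outside $A$. Its projections act on the variables
$J_A$ only.

The quenched and the averaged order parameters are
\[
m=m_\cK=\langle\chi\rangle_\cK=\Pi^\chi_\cK1,\qquad
\theta=\theta_\cK(\lambda)=\E\, m .
\]
The function $m$ is smooth. The following identities are well known, see
\cite{MNC,Ni}. A prime denotes the derivative in $\lambda$.

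\begin{proposition}\label{p1}
We have
\begin{equation}\label{der}
\theta=\|m\|^2,\qquad \theta'=\sum_{e\in E}\|\partial_em\|^2 .
\end{equation}
If $\cH$ is a subgroup of $\cK$, then
\begin{equation}\label{mono}
\theta_\cH-\theta_\cK=\|m_\cH-m_\cK\|^2\geq0,
\end{equation}
\begin{equation}\label{area}
\int_0^\infty\sum_{e\in E}\big(\E\langle\sigma_e\rangle_\cH-\E\langle\sigma_e\rangle_\cK\big)\,
{\rm d}\lambda\leq2\log[\cK:\cH].
\end{equation}
\end{proposition}

\begin{proof}
The functions $m_\cK$ and $m_\cH$ are the projections of the constant $1$ onto
nested subspaces. This gives $\theta=\|m\|^2$ and (\ref{mono}). For a function $f$
with bounded first and second derivatives,
\[
(\E f)'=\sum_e\E\big(\partial_ef+\tfrac12\partial_e^2f\big).
\]
Set $\mu_e=\langle\sigma_e\rangle_\cK=\Pi^e_\cK1$. Both $Z_\cK$ and $mZ_\cK$ are
fixed by $\partial_e^2$, so that $\partial_e^2m=-2\mu_e\partial_em$. Therefore
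\[
(\E\, m^2)'=\sum_e\E\big[(\partial_em)^2+2(1-\mu_e)\,m\,\partial_em\big].
\]
The function $m\,\partial_em$ is in the range of $\Pi^e_\cK$, to which $1-\mu_e$
is orthogonal. This proves (\ref{der}).

As $\E\mu_e^2=\E\mu_e$, we also have $(\E\log Z_\cK)'=\frac12\sum_e(1+\E\mu_e)$.
Thus the integrand in (\ref{area}) is $-2[\E\log(Z_\cK/Z_\cH)]'$. Averaging the
density $\gamma(J)e^{(J,1)}$ of $J$ over the action of $\cH$, we get
\[
\E\,\frac{Z_\cK}{Z_\cH}=\frac1{|\cH|}\int\gamma(J)Z_\cK(J)\,{\rm d}J=[\cK:\cH].
\]
By Jensen's inequality $0\leq\E\log(Z_\cK/Z_\cH)\leq\log[\cK:\cH]$, which yields
(\ref{area}).
\end{proof}

Here is the statistical meaning of $\theta$. Let $\sigma^*$ be uniform on $\cK$
and independent of $J$, and let $Y=J\sigma^*$ be observed. Then the conditional
expectation of $\chi(\sigma^*)$ is $m(Y)$, and its mean square is $\theta$. The
optimal estimator of $\chi(\sigma^*)$ errs with probability
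$P_{\rm err}=(1-\E|m|)/2$, whence
\begin{equation}\label{perr}
(1-\sqrt\theta)/2\leq P_{\rm err}\leq(1-\theta)/2 .
\end{equation}

\subsection{Lattice models}

The set of bonds of the infinite lattice is $\mathbb{B}=\Z^d\times I$, where $I$
is finite. All distances are taken in the supremum norm $|\cdot|$ of $\Z^d$. A
\emph{cube} of side $r$ is a set $(x+\{0,\dots,r-1\}^d)\times I$. The \emph{flip}
of a set $S$ of bonds is the configuration equal to $-1$ on $S$ and to $+1$
elsewhere.

\begin{definition}
A \emph{gauge structure} is the family of all translates of finitely many finite
subsets of $\mathbb{B}$. Its elements are called \emph{stars}. For a cube $Q$, the
\emph{wired group} $\Gw_Q$ is generated by the flips of the stars contained in
$Q$. The \emph{free group} $\Gf_Q$ is generated by the flips of the sets
$S\cap Q$, where $S$ runs through all stars. We abbreviate
$\Pi_Q=\Pi_{\Gf_Q}$ and $\Pi^e_Q=\Pi^e_{\Gf_Q}$.
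\end{definition}

The main examples are the \emph{$k$-cell models}, $1\leq k\leq d-1$. Their bonds
are the $k$-cells of the cubic lattice, each labeled by its lowest vertex and its
directions. A star consists of the $k$-cells containing a given $(k-1)$-cell. For
$k=1$ the stars generate the configurations $\sigma_{xy}=\omega_x\omega_y$ with
Ising spins $\omega_x=\pm1$. This is the Edwards-Anderson model. For $k=2$ one
obtains the random plaquette gauge model.

\subsection{Regular values of the parameter}

For $e\in Q$, we set
\[
\delta_Q(e)=\E\langle\sigma_e\rangle_{\Gw_Q}-\E\langle\sigma_e\rangle_{\Gf_Q}.
\]
If $Q\subset Q'$, then
$\Gw_Q\subset\Gw_{Q'}\subset\Gf_{Q'}\subset\Gf_Q\times\{\pm1\}^{Q'\setminus Q}$.
Hence (\ref{mono}) gives $0\leq\delta_{Q'}(e)\leq\delta_Q(e)$. Let $\delta_n$ be
the maximum of $\delta_Q((0,i))$ over $i\in I$, where $Q$ is the cube of side
$2n+1$ centered at the origin.

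\begin{definition}
A value $\lambda>0$ is called \emph{regular} if $\delta_n\to0$ as $n\to\infty$.
\end{definition}

\begin{lemma}\label{l-reg}
Lebesgue almost every $\lambda>0$ is regular.
\end{lemma}

\begin{proof}
Set $\delta_\infty=\lim_n\delta_n$ and let $Q$ be a cube of side $r$. By
monotonicity and translation invariance,
$r^d\delta_\infty\leq\sum_{e\in Q}\delta_Q(e)$. At most $Cr^{d-1}$ stars meet both
$Q$ and its complement, so that $\log[\Gf_Q:\Gw_Q]\leq Cr^{d-1}$. Now
(\ref{area}) gives $\int_0^\infty\delta_\infty\,{\rm d}\lambda\leq2C/r$ for every $r$.
\end{proof}

\section{The Results}\label{s3}

\subsection{General gauge structures}

In this subsection the gauge structure is arbitrary. Numbers $w_e\geq0$, indexed
by the bonds of a cube of side $R$, are called \emph{$\varepsilon$-small weights}
if $\sum_ew_e\leq\varepsilon R^d$.

\begin{theorem}\label{t1}
Let $\lambda$ be regular and $\varepsilon>0$. There exist a cube $Q$ and
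$\varepsilon$-small weights on it such that every smooth $\Gw_Q$-invariant
function $f$ of $J_Q$ obeys
\begin{equation}\label{key}
\|f-\Pi_Qf\|^2\leq\lambda\sum_{e\in Q}w_e\|\partial_ef\|^2 .
\end{equation}
\end{theorem}

Next we consider the torus $\mathbb{B}_L=(\Z/L\Z)^d\times I$ with large $L$. Let
$\mathcal{G}_L$ be the group generated by the flips of all its stars. By a
\emph{twisted system} we mean a sequence of groups
$\mathcal{G}_L\subset\cC_L\subset\{\pm1\}^{\mathbb{B}_L}$ and of characters
$\chi_L\neq1$ of $\cC_L$ with the following two properties. First, $\chi_L=1$ on
$\mathcal{G}_L$. Second, for every $R$ and all large $L$, the restriction of each
element of $\cC_L$ to each cube $Q$ of side $R$ belongs to $\Gf_Q$. We set
$\theta_L(\lambda)=\E\langle\chi_L\rangle_{\cC_L}$, which lies in $(0,1)$.

\begin{theorem}\label{t2}
For every twisted system and every regular $\lambda$,
\begin{equation}\label{diff}
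\lim_{L\to\infty}\frac{\theta_L'(\lambda)}{\theta_L(\lambda)[1-\theta_L(\lambda)]}=+\infty .
\end{equation}
Consequently, $\theta_L(\lambda_1)[1-\theta_L(\lambda_2)]\to0$ whenever
$0<\lambda_1<\lambda_2$.
\end{theorem}

\subsection{Spin glasses and gauge models}

For the $k$-cell model on the torus, $\mathcal{G}_L$ is the group of mod 2
coboundaries. Let $\cC_L$ be any larger group of $k$-cocycles, and let
$\chi_L\neq1$ be any character of $\cC_L$ which is trivial on $\mathcal{G}_L$.

\begin{theorem}\label{t3}
Let $d\geq2$ and $1\leq k\leq d-1$. There exist numbers $\lambda_L$, bounded away
from zero and infinity, such that for every small $\varepsilon>0$,
\[
\lim_{L\to\infty}\theta_L(\lambda_L-\varepsilon)=0,\qquad
\lim_{L\to\infty}\theta_L(\lambda_L+\varepsilon)=1 .
\]
\end{theorem}

For instance, let $k=1$ and let $\cC_L$ be generated by $\mathcal{G}_L$ and by the
flip of the bonds crossing a coordinate hyperplane. Then
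$\langle\chi_L\rangle_{\cC_L}=\tanh(F_L/2)$, where
\[
F_L=\log\big(Z^{\rm periodic}_L/Z^{\rm antiperiodic}_L\big)
\]
is the domain wall free energy. By (\ref{der}) the theorem says that $F_L\to0$ in
probability at $\lambda_L-\varepsilon$, and $F_L\to+\infty$ in probability at
$\lambda_L+\varepsilon$. If $\cC_L$ consists of all cocycles, then $\chi_L$ is a
logical bit of a toric code. By (\ref{perr}) its optimal error probability drops
from $1/2$ to $0$ at $\lambda_L$. The case $d=3$, $k=2$ is the Gaussian version of
the planar toric code with faulty measurements \cite{DKLP,WHP}.

Now we turn to the Edwards-Anderson model in $\Z^d$, $d\geq2$. Let $A,B\subset\Z^d$
be disjoint, where $A$ is non-void and $B$ has a finite complement. Let $Z^\pm$ be
the partition function with the spins fixed to $\pm1$ on $A$ and to $+1$ on $B$.
We set
\[
F(A,B)=\log(Z^+/Z^-),\qquad \theta_\lambda(A,B)=\E\tanh[F(A,B)/2].
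\]
By $A_\ell$ we denote the set of points at distance at most $\ell$ from $A$.

\begin{theorem}\label{t4}
For all $0<\lambda_1<\lambda_2$ and $\eta\in(0,1/2)$, there exists $\ell$ with the
following property. For all $A$, $B$ as above such that
$A_\ell\cap B_\ell=\emptyset$,
\[
\theta_{\lambda_1}(A,B)\geq\eta\quad\Longrightarrow\quad
\theta_{\lambda_2}(A_\ell,B_\ell)\geq1-\eta .
\]
\end{theorem}

For integers $0\leq r<n$, we write $F(r,n)$ and $\theta_\lambda(r,n)$ if
$A=\{|x|\leq r\}$ and $B=\{|x|\geq n\}$. Thus $F(r,n)$ is the free energy of a
droplet whose boundary is confined to an annulus, and
$M_n(\lambda)=\theta_\lambda(0,n)$ is the averaged magnetization at the center of a
box with plus boundary condition. By (\ref{der}) and (\ref{mono}),
\begin{equation}\label{two}
\E\langle\omega_0\omega_x\rangle=\E\big[\langle\omega_0\omega_x\rangle^2\big]\leq M_{|x|}(\lambda)
\end{equation}
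for $x\neq0$ in every centered box containing $x$, with free or plus boundary
condition.

\begin{theorem}\label{t5}
For every $d\geq2$, there exists $\lambda_*\in(0,\infty)$ with the following
properties.
\begin{itemize}
\item[(a)] If $\lambda<\lambda_*$, then $n^pM_n(\lambda)\to0$ for every $p$. In
particular, the ferromagnetic and the spin glass susceptibilities are finite.
\item[(b)] If $\lambda>\lambda_*$, then for every integer $K\geq2$,
\begin{equation}\label{dens}
\limsup_{N\to\infty}\frac1N\sum_{j=1}^N\theta_\lambda(K^j,K^{j+1})=1 .
\end{equation}
That is, $F(K^j,K^{j+1})\to+\infty$ in probability along a set of $j$ of upper
density one.
\end{itemize}
\end{theorem}

\subsection{Comments}\label{ss-com}

\begin{itemize}
\item {\bf Theorem \ref{t1}.} With $w_e=1$ the estimate (\ref{key}) follows from
(\ref{poi}), so the point is that the weights are small. The question resembles
Varadhan's description of closed forms in the theory of nongradient systems
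\cite{Va}, although we use none of its results. The ingredients of our proof are
the Brascamp-Lieb inequality \cite{BL}, the decomposition of Hoeffding and
Efron-Stein \cite{ES}, and the comparison of boundary conditions through the
pressure, which goes back to \cite{LML}.

\item {\bf Theorem \ref{t2}} is an analogue of Russo's approximate zero-one law
\cite{Ru} for a posterior mean, which is neither Boolean nor monotone in the
disorder. Its counterpart for real spins is false. Indeed, observe the gradient of
an unknown real function on the two-dimensional torus in Gaussian noise of
variance $1/\lambda$, and test whether the function has period $0$ or $1$ in the
first direction. The harmonic form of period $1$ has unit norm for every $L$.
Hence the log-likelihood ratio is Gaussian with mean $\lambda/2$ and variance
$\lambda$ for every $L$. In our proof such behavior is excluded by Lemma
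\ref{l-bl}.

\item {\bf Theorem \ref{t3}.} For erasure noise the corresponding problem is
homological percolation, whose threshold was studied in \cite{DKS}. For Gaussian
noise, Tillich and Z\'emor \cite{TZ} proved a sharp threshold for recovering the
whole codeword. Their bound depends on the minimal distance of the code, which for
$\cC_L$ is at most the size of a star. Thresholds for single bits of Reed-Muller
codes were obtained in \cite{AS,RP} by means of the symmetry and nesting of these
codes; the Efron-Stein decomposition is used there as well. As in Friedgut's
theorem \cite{Fr}, we do not prove that $\lambda_L$ converges. Nonrigorous
estimates of such thresholds for $2\leq d\leq5$ may be found in \cite{MT}.

\item {\bf Theorems \ref{t4}, \ref{t5}.} The results of \cite{AB,AMM,HM,PW} treat
weak and strong signals, and leave an interval of parameters in between. Theorem
\ref{t5} covers every $\lambda\neq\lambda_*$. It implies that there is at most one
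$\lambda$ at which $M_n$ is bounded from below by a power of $n$ while
$\theta_\lambda(r,2r)$ stays away from $1$. It falls short of the full analogue of
\cite{ABF} in two respects: the decay in (a) is not shown to be exponential, and
(b) is not shown to imply spontaneous magnetization. Our method gives no useful
bound on the width of the windows, and it does not cover $\pm J$ couplings.
\end{itemize}

\section{Properties of the Gauge Projections}\label{s4}

\subsection{A Poincar\'e inequality modulo gauge}

\begin{lemma}\label{l-bl}
For every subgroup $\cK\subset\{\pm1\}^E$ and every smooth $f$,
\begin{equation}\label{bl}
\|f-\Pi_\cK f\|^2\leq\lambda\sum_{e\in E}\|\partial_ef-\Pi^e_\cK\partial_ef\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $\sigma\in\cK$. By (\ref{joint}) the conditional law of $J$ given $\sigma$ has
a density proportional to $e^{-W}$, where
\[
W(J)=\frac{(J,J)}{2\lambda}-(J,1+\sigma)+\log Z_\cK(J).
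\]
As $\log Z_\cK$ is convex, the Hessian of $W$ is bounded from below by
$1/\lambda$. By the Brascamp-Lieb inequality (Theorem 4.1 in \cite{BL}), the
variance of a smooth function $h$ under this law is at most $\lambda$ times the
mean of $\sum_e(\partial_eh)^2$. We take $h(J)=f(J)-f(J\sigma)$. The map
$J\mapsto J\sigma$ preserves $W$ and changes the sign of $h$, so that $h$ has zero
conditional mean. Furthermore,
\[
\partial_eh(J)=(\partial_ef)(J)-\sigma_e(\partial_ef)(J\sigma).
\]
Averaging over $\sigma$ and applying (\ref{dist}) to both sides we get (\ref{bl}).
\end{proof}

\subsection{Comparison of wired and free projections}

At a regular $\lambda$, a local function which is nearly covariant for the wired
group is nearly covariant for the free one.

\begin{lemma}\label{l-mix}
Let $\lambda$ be regular, $r\in\mathbb{N}$, and $\varepsilon>0$. There exists $n$
with the following property. Let $b$ be a cube of side $r$, and let $Q$ be a cube
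containing all bonds within distance $n$ of $b$. Then for every $e\in b$ and every
square integrable function $g$ of $J_b$,
\begin{equation}\label{mix}
\|g-\Pi^e_Qg\|^2\leq2\,\|g-\Pi^e_{\Gw_Q}g\|^2+\varepsilon\|g\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Set $\cH=\Gw_Q$, $\cK=\Gf_Q$, and $\Gamma=\Gf_b$. Let $b^+$ be the union of the
stars meeting $b$. We take $n$ so large that $b^+\subset Q$. Then the restrictions
of both $\cH$ and $\cK$ to $b$ are equal to $\Gamma$. Let $p_\cH$ and $p_\cK$ be
the laws of $\sigma_b$ under the two Gibbs measures with $J_b$ replaced by zero.
They are probability vectors on $\Gamma$, independent of $J_b$. The true laws of
$\sigma_b$ are proportional to $p_\cH(\tau)e^{(J_b,\tau)}$ and
$p_\cK(\tau)e^{(J_b,\tau)}$. Hence, for all $J_b$, their total variation distance
is at most
\[
\Theta=\min\{1,2\Delta(p_\cH,p_\cK)\},\qquad
\Delta(p,q)=\max_{\tau\in\Gamma}\big|\log[p(\tau)/q(\tau)]\big| .
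\]

Let us show that $\E\Theta\to0$ as $n\to\infty$, uniformly in $Q$. Every element
of $\Gamma$ is the restriction of an element of $\cH$ supported in $b^+$.
Multiplication by the latter changes a weight by a factor of at most $e^{2X}$,
where $X=\sum_{e\in b^+\setminus b}|J_e|$. Therefore
\begin{equation}\label{low}
\min_\tau p_\cH(\tau),\ \min_\tau p_\cK(\tau)\geq|\Gamma|^{-1}e^{-2X}.
\end{equation}
For strictly positive probability vectors $p,q$ on $\Gamma$, let $v(p,q)$ be the
variance with respect to $J_b$ of
\[
\log\sum_\tau p(\tau)e^{(J_b,\tau)}-\log\sum_\tau q(\tau)e^{(J_b,\tau)} .
\]
The function $v$ is continuous. As the exponentials are linearly independent, it
vanishes only if $p=q$. By compactness, for all $\kappa,t>0$ there exists
$c(\kappa,t)>0$ such that $v(p,q)\geq c(\kappa,t)$ whenever $p,q\geq\kappa$ and
$\Delta(p,q)\geq t$. On the other hand, (\ref{poi}) and (\ref{mono}) give
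\[
\E\,v(p_\cH,p_\cK)=\V_b\Big(\log\frac{Z_\cH}{Z_\cK}\Big)
\leq\lambda\sum_{e'\in b}\big\|\langle\sigma_{e'}\rangle_\cH-\langle\sigma_{e'}\rangle_\cK\big\|^2
\leq\lambda|b|\delta_n .
\]
Together with (\ref{low}) this yields
\[
\E\Theta\leq2t+\mathbb{P}\big(e^{-2X}<\kappa|\Gamma|\big)+\lambda|b|\delta_n/c(\kappa,t).
\]
We choose first $t$ and $\kappa$, and then $n$, so that $\E\Theta\leq\varepsilon/4$.

The quantity $[g(J)-\sigma_eg(J\sigma)]^2$ is invariant under (\ref{swap}). Let
$\varphi(J,\sigma)$ be its product with the indicator of the event
$|g(J\sigma)|\leq|g(J)|$. Then $0\leq\varphi\leq4g(J)^2$, and $\varphi$ depends on
$\sigma$ through $\sigma_b$ only. By (\ref{swap}) and (\ref{dist}),
\[
\|g-\Pi^e_\cK g\|^2\leq\E\langle\varphi\rangle_\cK
\leq\E\langle\varphi\rangle_\cH+4\,\E[\Theta g^2]
\leq2\,\|g-\Pi^e_\cH g\|^2+4\,\E\Theta\cdot\|g\|^2 ,
\]
where we used that $\Theta$ is independent of $J_b$.
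\end{proof}

\section{Proof of Theorems \ref{t1}, \ref{t2}}\label{s5}

\subsection{Proof of Theorem \ref{t1}}

We first prove (\ref{key}) with an error term. It measures how far $f$ is from
being a sum of functions of small cubes.

\begin{lemma}\label{l-step}
Let $\lambda$ be regular, $r\in\mathbb{N}$, and $\varepsilon>0$. There exist a cube
$Q$, whose side is a multiple of $r$, and $\varepsilon$-small weights on it such
that every smooth $\Gw_Q$-invariant function $f$ of $J_Q$ obeys
\begin{equation}\label{step}
\|f-\Pi_Qf\|^2\leq2\Big[\sum_b\V_b(f)-\V_Q(f)\Big]
+\lambda\sum_{e\in Q}w_e\|\partial_ef\|^2 .
\end{equation}
Here $b$ runs through the partition of $Q$ into cubes of side $r$.
\end{lemma}

\begin{proof}
Fix an integer $N\geq18|I|/\varepsilon$. We choose the scales
$r=r_0<r_1<\dots<r_N$, each dividing the next, as follows. Partition a cube of side
$r_j$ into cubes of side $r_{j-1}$. Call a small cube \emph{deep} if Lemma
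\ref{l-mix}, with $1/N$ in place of $\varepsilon$, applies to it and to the big
cube. We take $r_j$ so large that the fraction of small cubes which are not deep
is at most $1/N$.

Let $Q$ have side $r_N$, and let $\cP_j$ be its partition into cubes of side $r_j$.
By $b_j(e)$ we denote the cube of $\cP_j$ containing $e$. For $b\in\cP_j$, set
$f_b=\E[f\,|\,J_b]-\E f$, and
\[
U_j=\E f+\sum_{b\in\cP_j}f_b,\qquad
\widetilde U_j=\E f+\sum_{b\in\cP_j}\Pi_bf_b .
\]
The function $\widetilde U_j$ is $\Gf_Q$-invariant. Therefore
\begin{equation}\label{s1}
\|f-\Pi_Qf\|^2\leq2\|f-U_j\|^2+2\|U_j-\widetilde U_j\|^2 .
\end{equation}

To estimate the first term we note that $U_j$ is the orthogonal projection of $f$
onto the sums of functions of single cubes of $\cP_j$. Hence
$\|f-U_j\|\leq\|f-U_0\|$. Consider the orthogonal decomposition
\[
f=\sum_{T\subset\cP_0}f^T,\qquad
f^T=\prod_{b\in T}(1-\E_b)\prod_{b\in\cP_0\setminus T}\E_b\,f .
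\]
Then $U_0$ is the sum of the terms with $|T|\leq1$, and
\begin{equation}\label{s2e}
\|f-U_j\|^2\leq\sum_{|T|\geq1}(|T|-1)\|f^T\|^2=\sum_{b\in\cP_0}\V_b(f)-\V_Q(f).
\end{equation}

In the second term, the functions $f_b-\Pi_bf_b$, $b\in\cP_j$, are independent and
centered. Set $g_{e,j}=\E[\partial_ef\,|\,J_{b_j(e)}]=\partial_ef_{b_j(e)}$. Applying
Lemma \ref{l-bl} in each cube we get
\begin{equation}\label{s3e}
\|U_j-\widetilde U_j\|^2\leq\lambda\sum_{e\in Q}
\big\|(1-\Pi^e_{b_j(e)})g_{e,j}\big\|^2 .
\end{equation}
Each summand is at most $\|\partial_ef\|^2$. Let now $j\geq1$, $b=b_j(e)$, and
suppose that $b_{j-1}(e)$ is deep in $b$. The group $\Gw_b$ is contained in
$\Gw_Q$ and does not act on the variables outside $b$. Hence $f_b$ is
$\Gw_b$-invariant, and $g_{e,j}$ is fixed by $\Pi^e_{\Gw_b}$. Then Lemma
\ref{l-mix} gives
\[
\big\|(1-\Pi^e_b)g_{e,j-1}\big\|^2\leq2\|g_{e,j}-g_{e,j-1}\|^2+N^{-1}\|\partial_ef\|^2,
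\]
and, by the triangle inequality,
\[
\big\|(1-\Pi^e_b)g_{e,j}\big\|^2\leq6\|g_{e,j}-g_{e,j-1}\|^2+2N^{-1}\|\partial_ef\|^2 .
\]
For a fixed $e$ the sequence $(g_{e,j})_j$ is a martingale, so that
\[
\sum_{j=1}^N\|g_{e,j}-g_{e,j-1}\|^2\leq\|\partial_ef\|^2 .
\]
Let $\nu_e$ be the fraction of $j\in\{1,\dots,N\}$ for which $b_{j-1}(e)$ is not
deep in $b_j(e)$. The average of $\nu_e$ over $Q$ is at most $1/N$. From
(\ref{s3e}) we obtain
\[
\frac1N\sum_{j=1}^N\|U_j-\widetilde U_j\|^2\leq
\lambda\sum_{e\in Q}\Big(\frac8N+\nu_e\Big)\|\partial_ef\|^2 .
\]
Now we average (\ref{s1}) over $j$ and use (\ref{s2e}). This gives (\ref{step})
with $w_e=16/N+2\nu_e$. The sum of these weights is at most
$18|I|r_N^d/N\leq\varepsilon r_N^d$.
\end{proof}

Below we use that commuting orthogonal projections $P_1,\dots,P_n$ obey
\begin{equation}\label{comm}
\|f-P_1\cdots P_nf\|^2\leq\sum_i\|f-P_if\|^2 .
\end{equation}

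\noindent\textbf{Proof of Theorem \ref{t1}:}
Fix an integer $N\geq4|I|/\varepsilon$ and set $R_0=1$. For $i=1,\dots,N$, let
$R_i$ be the side of the cube given by Lemma \ref{l-step} for $r=R_{i-1}$ and
$\varepsilon/2$. Let $Q$ have side $R_N$, and let $\mathcal{Q}_i$ be its partition
into cubes of side $R_i$. We put the weights of that lemma on each cube of
$\mathcal{Q}_i$ and denote them by $w^{(i)}_e$. Set
$T_i=\sum_{b\in\mathcal{Q}_i}\V_b(f)$.

The projections $\Pi_b$, $b\in\mathcal{Q}_i$, commute, and their product maps $f$
to a $\Gf_Q$-invariant function. For fixed $J_{Q\setminus b}$, the function $f$ is
$\Gw_b$-invariant. We apply Lemma \ref{l-step} to it and integrate over
$J_{Q\setminus b}$. By (\ref{comm}),
\[
\|f-\Pi_Qf\|^2\leq\sum_{b\in\mathcal{Q}_i}\|f-\Pi_bf\|^2
\leq2(T_{i-1}-T_i)+\lambda\sum_{e\in Q}w^{(i)}_e\|\partial_ef\|^2 .
\]
We average this over $i$ and estimate $T_0$ by (\ref{poi}). This yields
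(\ref{key}) with the weights $w_e=2/N+N^{-1}\sum_iw_e^{(i)}$, which are
$\varepsilon$-small. $\square$

\subsection{Estimates for the order parameter}

Let $\cC\subset\{\pm1\}^E$ be a group with a character $\chi$. As before,
$m=\langle\chi\rangle_\cC$ and $\theta=\E\,m$. We also set
\[
D=\E\big[m^2(1-m^2)\big].
\]
A cube $Q\subset E$ is called \emph{neutral} if $\Gw_Q$ is contained in the kernel
of $\chi$, and the restriction of $\cC$ to $Q$ is contained in $\Gf_Q$.

\begin{lemma}\label{l-D}
Let $Q_1,\dots,Q_n$ be disjoint neutral translates of the cube of Theorem
\ref{t1}, equipped with the translated weights. Let $E_0$ be the set of the
remaining bonds. Then
\begin{equation}\label{D}
D\leq\lambda\sum_{e\in E\setminus E_0}w_e\|\partial_em\|^2+\V_{E_0}(m).
\end{equation}
\end{lemma}

\begin{proof}
As $m$ is $\chi$-covariant, we have $\Pi_\cC m=m^2$, and hence
$D=\|m\|^2-\|\Pi_\cC m\|^2$. Thus $D$ is the squared distance from $m$ to the
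$\cC$-invariant functions. By neutrality,
$\E_{E_0}\Pi_{Q_1}\cdots\Pi_{Q_n}m$ is such a function, and $m$ is
$\Gw_{Q_i}$-invariant for each $i$. It remains to use (\ref{comm}) and to apply
Theorem \ref{t1} in each $Q_i$ with the other couplings fixed.
\end{proof}

A small $D$ means that $m^2$ is close to $0$ or to $1$. The next lemma shows that
if both values are likely, then $\theta'$ is large.

\begin{lemma}\label{l-ch}
For all $\cC$, $\chi$, and $\lambda$,
\begin{equation}\label{ch}
\theta(1-\theta)\leq3D+8\sqrt{\lambda\theta'D}.
\end{equation}
\end{lemma}

\begin{proof}
Set $y=m^2$ and $u=3y^2-2y^3$. Then $\E y=\theta$ and $|u-y|\leq y(1-y)$, whence
\[
\theta(1-\theta)=D+\E(y-\E y)^2\leq D+\E|y-\E y|\leq3D+\E|u-\E u| .
\]
The Gaussian $L^1$ Poincar\'e inequality of Maurey and Pisier \cite{Pi} states that
$\E|u-\E u|\leq\sqrt{\pi\lambda/2}\;\E|\nabla u|_2$, where $|\cdot|_2$ is the
Euclidean norm. Here
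\[
|\nabla u|_2\leq12\,y(1-y)|\nabla m|_2\leq6\sqrt{y(1-y)}\,|\nabla m|_2 .
\]
The Cauchy-Schwarz inequality and (\ref{der}) complete the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t2}}

Let $\lambda$ be regular, $\varepsilon>0$, and let $R$ be the side of the cube of
Theorem \ref{t1}. For large $L$, all cubes of side $R$ in $\mathbb{B}_L$ are
neutral. We pack $\lfloor L/R\rfloor^d$ of them into the torus and shift the
packing by a uniformly distributed vector. A given bond occupies a given position
inside a cube with probability at most $R^{-d}$, so that its expected weight is at
most $\varepsilon$. It is left uncovered with probability at most $dR/L$. We average
(\ref{D}) over the shift and use (\ref{poi}) and (\ref{der}). For large $L$ this
gives
\[
D\leq(\varepsilon+dR/L)\lambda\theta_L'\leq2\varepsilon\lambda\theta_L' .
\]
Then by (\ref{ch}),
$\theta_L(1-\theta_L)\leq(6\varepsilon+8\sqrt{2\varepsilon})\lambda\theta_L'$, which
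proves (\ref{diff}).

By Lemma \ref{l-reg} and Fatou's lemma, the integral of the ratio in (\ref{diff})
over $[\lambda_1,\lambda_2]$ tends to infinity. This integral is equal to
\[
\log\frac{\theta_L(\lambda_2)[1-\theta_L(\lambda_1)]}{\theta_L(\lambda_1)[1-\theta_L(\lambda_2)]},
\]
which yields the second claim. $\square$

\section{Proof of Theorems \ref{t3} -- \ref{t5}}\label{s6}

\subsection{Weak and strong signals}

The following bounds are standard, cf.\ \cite{DKLP,HM,PW}.

\begin{lemma}\label{l-ends}
There exist $0<\lambda_-<\lambda_+<\infty$, depending on $d$ only, such that
$\theta_L(\lambda_-)\to0$ and $\theta_L(\lambda_+)\to1$ in the setting of Theorem
\ref{t3}. Moreover, $M_n(\lambda_-)$ decays exponentially, and
$M_n(\lambda_+)\geq1/2$ for all $n$.
\end{lemma}

\begin{proof}
Call two $k$-cells adjacent if their lowest vertices are at distance at most $1$.
There are at most $C^n$ connected sets of $n$ cells containing a given cell. The
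connected components of a mod 2 cycle are cycles, and those of a cocycle are
cocycles. For large $L$, a connected cycle with fewer than $L/2$ cells lies in a
contractible box, and hence is a boundary. A connected cocycle with fewer than
$L/2$ cells misses a translate of each coordinate $k$-torus, and hence is a
coboundary.

The Gaussian laws with variance $\lambda$ and means $\pm\lambda$ are at total
variation distance $\alpha\leq\sqrt\lambda$. Hence the observation $Y=J\sigma^*$
can be simulated if each $\sigma^*_e$ is revealed independently with probability
$\alpha$. Given the revealed values, $\chi_L(\sigma^*)$ has zero mean unless
$\chi_L(\sigma)=\prod_{e\in S}\sigma_e$ on $\cC_L$ for a set $S$ of revealed bonds.
Such an $S$ is a cycle and not a boundary. Thus
\[
\theta_L\leq|\mathbb{B}_L|\sum_{n\geq L/2}(C\alpha)^n .
\]
In the same way $M_n$ is at most the probability that the revealed bonds join the
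origin to distance $n$. This settles the case of small $\lambda$.

For large $\lambda$, by (\ref{mono}) we may assume that $\cC_L$ consists of all
cocycles. If $\chi_L(\sigma)=-1$, then the set $\{e:\sigma_e=-1\}$ has a component
$S$ with at least $L/2$ cells, whose flip belongs to $\cC_L$. For a fixed $S$ of
this kind, the Gibbs probability that $\sigma=-1$ on $S$ is at most
\[
\min\Big\{1,\exp\Big(-2\sum_{e\in S}J_e\Big)\Big\}\leq\exp\Big(-\sum_{e\in S}J_e\Big).
\]
The mean of the right-hand side is $e^{-\lambda|S|/2}$. Hence
\[
1-\theta_L\leq2|\mathbb{B}_L|\sum_{n\geq L/2}\big(Ce^{-\lambda/2}\big)^n .
\]
The same estimate, summed over the Peierls contours around the origin, gives
$M_n\geq1/2$ for large $\lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{t3}}

The restriction of a cocycle to a contractible box is a coboundary. Therefore
$(\cC_L,\chi_L)$ is a twisted system. The function $\theta_L$ is continuous and
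nondecreasing. By Lemma \ref{l-ends}, for large $L$ there exists
$\lambda_L\in(\lambda_-,\lambda_+)$ with $\theta_L(\lambda_L)=1/2$. Let
$0<\varepsilon<\lambda_-$. It is enough to prove the claim along a subsequence on
which $\lambda_L$ converges, say to $\bar\lambda$. For large $L$,
\[
\tfrac12\,\theta_L(\lambda_L-\varepsilon)\leq
\theta_L(\bar\lambda-2\varepsilon/3)\big[1-\theta_L(\bar\lambda-\varepsilon/3)\big],
\]
\[
\tfrac12\big[1-\theta_L(\lambda_L+\varepsilon)\big]\leq
\theta_L(\bar\lambda+\varepsilon/3)\big[1-\theta_L(\bar\lambda+2\varepsilon/3)\big].
\]
Both right-hand sides tend to zero by Theorem \ref{t2}. $\square$

\subsection{Proof of Theorem \ref{t4}}

The cubes touching $A$ or $B$ need not be neutral. To control them we average over
the positions of the two boundaries.

Let $E$ be the set of bonds with an endpoint outside $B$. For $t=0,\dots,\ell$,
consider the spin configurations which are constant on $A_t$ and equal to $+1$ on
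$B_t$. They are determined by the bond variables $\sigma_{xy}=\omega_x\omega_y$,
which form a group $\cC^t\subset\{\pm1\}^E$. The common spin on $A$ is a character
$\chi$ of this group. Let $m_t$, $\theta_t$, $D_t$ be the corresponding quantities.
Then $\theta_t=\theta_\lambda(A_t,B_t)$. The groups $\cC^t$ decrease, so that
$\theta_t$ is nondecreasing both in $t$ and in $\lambda$.

Let $\lambda$ be regular, $\varepsilon>0$, and let $R$ be the side of the cube of
Theorem \ref{t1}. Suppose that $t+R\leq\ell$. Call a bond \emph{active} if it is
contained neither in $A_{t+R}$ nor in $B_{t+R}$. The function $m_{t+R}$ depends on
the couplings of the active bonds only. We tile $\mathbb{B}$ by a grid of cubes of
side $R$ and keep those cubes which contain an active bond. The endpoints of the
bonds of one cube are within distance $R$ of each other. Hence, for a cube which we
keep, they all lie outside $A_t\cup B_t$, and the cube is neutral for $\cC^t$. The
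set $E_0$ of the remaining bonds contains no active bond. Thus by (\ref{mono}),
\[
\V_{E_0}(m_t)\leq\|m_t-m_{t+R}\|^2=\theta_{t+R}-\theta_t .
\]
Averaging (\ref{D}) over the $R^d$ shifts of the grid we obtain
\[
D_t\leq\varepsilon\lambda\theta_t'+\theta_{t+R}-\theta_t .
\]
Let a bar denote the average over $t=0,\dots,\ell-1$. For the at most $R$ values
$t>\ell-R$ we use $D_t\leq1$. The differences $\theta_{t+R}-\theta_t$ sum to at most
$R$. Therefore
\begin{equation}\label{barD}
\bar D\leq\varepsilon\lambda\bar\theta'+2R/\ell .
\end{equation}

Suppose now that for every $\ell$ there is a pair $A,B$ violating the claim. For
this pair, $\eta\leq\theta_t\leq1-\eta$ for all $t$ and all
$\lambda\in[\lambda_1,\lambda_2]$. Then (\ref{ch}) and the Cauchy-Schwarz inequality
give
\begin{equation}\label{barch}
\eta(1-\eta)\leq3\bar D+8\sqrt{\lambda\bar\theta'\bar D}.
\end{equation}
Let $\lambda\in[\lambda_1,\lambda_2]$ be regular. If $\bar\theta'(\lambda)\leq C$ for
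infinitely many $\ell$, then (\ref{barD}) and (\ref{barch}) yield
$\eta(1-\eta)\leq(3\varepsilon+8\sqrt\varepsilon)\lambda C$ for every
$\varepsilon>0$, which is impossible. Thus $\bar\theta'(\lambda)\to\infty$ as
$\ell\to\infty$, for almost every $\lambda\in[\lambda_1,\lambda_2]$. By Fatou's lemma
this contradicts the bound
$\int_{\lambda_1}^{\lambda_2}\bar\theta'\,{\rm d}\lambda\leq1$. $\square$

\subsection{Proof of Theorem \ref{t5}}

First we note that for $0\leq r_1<n_1\leq r_2<\dots\leq r_q<n_q\leq n$,
\begin{equation}\label{sub}
M_n(\lambda)\leq\prod_{i=1}^q\theta_\lambda(r_i,n_i).
\end{equation}
Indeed, restrict the spins to be constant on $\{|x|\leq r_1\}$ and on each layer
$\{n_i\leq|x|\leq r_{i+1}\}$, and to be $+1$ on $\{|x|\geq n_q\}$. By (\ref{mono})
this can only increase the averaged magnetization. The resulting group is the
direct product of the groups of the $q$ annuli, which act on disjoint sets of
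bonds, and $\omega_0$ is the product of their characters. As the couplings are
independent, (\ref{sub}) follows.

Let $\lambda_*$ be the supremum of those $\lambda$ for which $n^pM_n(\lambda)\to0$
for every $p$. By Lemma \ref{l-ends} and the monotonicity in $\lambda$, we have
$\lambda_*\in[\lambda_-,\lambda_+]$. Claim (a) follows from the same monotonicity
and from (\ref{two}).

Suppose that (\ref{dens}) fails for some $\lambda_2>\lambda_*$ and some $K$. Then
there exists $c\in(0,1/2)$ such that, for all large $N$, at least $cN$ indices
$j\leq N$ obey
\begin{equation}\label{good}
\theta_{\lambda_2}(K^j,K^{j+1})<1-c .
\end{equation}
Fix $\lambda_1\in(\lambda_*,\lambda_2)$ and $\eta\in(0,c)$, and let $\ell$ be given by
Theorem \ref{t4}. Choose $j_0$ such that $K^{j_0-1}\geq\ell$. If $j\geq j_0$ obeys
(\ref{good}), then Theorem \ref{t4} and (\ref{mono}) give
\[
\theta_{\lambda_1}(K^{j-1},K^{j+2})\leq\theta_{\lambda_1}(K^j-\ell,K^{j+1}+\ell)<\eta .
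\]
At least one third of these $j$ lie in one residue class modulo $3$, and the
corresponding annuli do not overlap. Hence by (\ref{sub}), for all large $N$,
\[
M_n(\lambda_1)\leq\eta^{(cN-j_0)/3}\qquad\text{whenever}\quad n\geq K^{N+2}.
\]
It follows that
\[
\liminf_{n\to\infty}\frac{\log[1/M_n(\lambda_1)]}{\log n}\geq\frac{c\log(1/\eta)}{3\log K}.
\]
As $\eta$ is arbitrarily small, $M_n(\lambda_1)$ decays faster than any power. This
contradicts $\lambda_1>\lambda_*$ and proves (b). $\square$

\end{document}
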